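# Tight Hardness of Dominant-Strategy Auctions for XOS Bidders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor, the best approximation ratio of deterministic dominant-strategy combinatorial auctions for XOS and subadditive bidders. With $n$ bidders, $m$ items and $2^\gamma$ bits of communication, it is $\Theta(\min\{n,\sqrt{m/\gamma}\})$. The best previous lower bound was $\Omega((m/\gamma)^{1/5})$. For gross substitutes and submodular bidders we raise the exponent from $1/7$ to $1/4$. These bounds, and the tight bound for general valuations, hold even when all values are polynomially bounded integers.

## 1. Introduction

### Previous results

Dobzinski, Ron and Vondrák [DRV22] proved that no deterministic dominant-strategy incentive-compatible (DSIC) mechanism with polynomial communication achieves an $m^{1-\varepsilon}$ approximation for general valuations. They asked for the right ratio for subadditive, XOS, submodular and gross substitutes (GS) valuations.

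The best known lower bounds are due to Qiu [Q26]. The best upper bounds are the simultaneous maximal-in-range mechanisms of Qiu and Weinberg [QW24]. For $2^\gamma$ bits of communication, they compare with ours as follows.

| Valuations | Lower bound [Q26] | This paper | Upper bound [QW24] |
|---|---|---|---|
| XOS, subadditive | $\Omega((m/\gamma)^{1/5})$ | $\Omega(\sqrt{m/\gamma})$ | $O(\sqrt{m/\gamma})$ |
| GS, submodular | $\Omega((m/\gamma)^{1/7})$ | $\Omega((m/\gamma)^{1/4}/\log^5 m)$ | $O(\sqrt{m/\gamma})$ |
| General | $\Omega(m/\gamma)$ | $\Omega(m/\gamma)$, with polynomial values | $O(m/\gamma)$ |

The proofs in [DRV22, Q26] use values spanning a doubly exponential range. Ours use integers with $O(\log m)$ bits.

### New results

**Theorem 1.** *Let $m\ge2$ and $\log_2 m\le\gamma\le m$. Consider a deterministic, individually rational DSIC mechanism with no negative transfers, for $n$ bidders and $m$ items, that uses at most $2^\gamma$ bits. Suppose it is an $\alpha$-approximation for the valuations in a class $\mathcal C$ whose values are integers in $[0,m^{25}]$.*

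*(a) If $\mathcal C$ is XOS, then $\alpha=\Omega(\min\{n,\sqrt{m/\gamma}\})$.*

*(b) If $\mathcal C$ is GS and $n\ge m^{3/4}$, then $\alpha=\Omega((m/\gamma)^{1/4}/\log^5 m)$.*

*(c) If $\mathcal C$ is the class of all monotone valuations and $n\ge m^2$, then $\alpha=\Omega(m/\gamma)$.*

Part (a) is tight for XOS and subadditive valuations whenever $n\le\mathrm{poly}(m)$ and $\gamma$ is at least a sufficiently large multiple of $\log m$. A second-price auction for the grand bundle has ratio $n$, and [QW24] gives $O(\sqrt{m/\gamma})$. Thus the optimal ratio with polynomial communication is $\Theta(\sqrt{m/\log m})$. By contrast, randomized universally truthful mechanisms achieve $O(\log\log m)$ for XOS bidders [RS26].

Part (b) improves on [Q26] once $m/\gamma$ exceeds a fixed power of $\log m$, but it does not match the upper bound. In part (c), only the bound on the values is new. We claim nothing about mechanisms that are only ex-post incentive compatible.

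### Method and credit

The earlier proofs turn a DSIC mechanism into a simultaneous algorithm and then discard incentives. That method cannot prove (a), because simultaneous algorithms achieve $\tilde O(m^{1/3})$ for subadditive valuations [DNO14].

We first show that, on a suitable distribution, one round of messages divides the items into disjoint regions, and each bidder's bundle lies in her region. We then use incentives a second time. Any menu that gives a bidder substantial value also makes her demand items that her message could not have identified. Her region must therefore be large, which is impossible for many bidders at once.

Several ingredients are borrowed. Lemma 3 is the contingent-strategy argument of [RSTWZ21, DRV22]. Forcing messages through a very valuable single item appears in [Q26]. Hiding a private set among decoys that meet a common center goes back to [DNO14, A17], and Section 7 adapts the distribution of [DRV22]. We break ties as in the isolation lemma [MVV87]. Lemma 8 is an elementary relative of Maurey's inequality [M91], and Lemma 9 adapts the uncrossing argument of [BH11].

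## 2. Model

The item set is $M$. Valuations are monotone and vanish on $\emptyset$. An XOS valuation is a maximum of nonnegative additive functions, called clauses. A unit-demand valuation satisfies $v(S)=\max_{x\in S}v(\{x\})$.

We use two standard facts (see [PL17] for GS). Each class in Theorem 1 contains the unit-demand valuations and is closed under positive scaling and under adding a nonnegative additive valuation. Matroid rank functions are GS.

As in [DRV22, Q26], a mechanism is a finite protocol tree. At each internal node the bidders simultaneously send public messages, and different message tuples lead to different children. Leaves specify an allocation and payments. A strategy chooses a message at each node, and each valuation has a prescribed strategy. The mechanism is DSIC if the prescribed strategy is optimal against all strategies of the other bidders.

Individual rationality and no negative transfers mean that utilities and payments are nonnegative under prescribed play. In particular, the empty bundle gives utility zero, and positive utility requires positive value.

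Put $C=2^\gamma\ge m$. After contracting nodes where nobody has a choice, the tree has depth at most $C$, and each bidder has at most $2^C$ messages at each node.

We may assume that $\gamma$ is an integer and that $\alpha\le m$. Since $\alpha\ge1$, we may also assume that the expression inside the relevant $\Omega(\cdot)$ exceeds a large constant. Surplus bidders can be fixed to the zero valuation, and we will always have $8\le n\le m^2$. Finally, we rescale so that the **domain** consists of the valuations in $\mathcal C$ whose values are multiples of $m^{-10}$ in $[0,m^{15}]$.

Fix a profile $w$ of the bidders other than $i$. The **menu** of $i$ is the finite set of bundle–price pairs $(S,p)$ that valuations in the domain receive against $w$. Valuation $v$ receives an entry maximizing $v(S)-p$, and we denote this maximum by $U_i(v,w)$. An item is **essential** if it belongs to every maximizing entry.

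## 3. Reduction to one round

Let $\bar v$ be a random integer-valued valuation in $\mathcal C$ with $\bar v(M)\le m^2$. Let the **noise** $\xi$ be an independent additive valuation whose item values are independent and uniform on $m^{-10}\cdot\{1,\dots,m^9\}$. Noise contributes at most $1$ to the welfare of any allocation. Let $\nu$ be the law of $\bar v+\xi$.

Fix $0<\omega\le m^2$. A valuation $v$ in the domain is **small** if $n$ bidders who all have valuation $v$ have optimal welfare at most $\omega$. A profile is small if all its valuations are small.

**Proposition 2.** *Let $s$ and $t\le n/2$ be positive integers, and let $\tau>0$. Suppose that $\alpha<t\tau/\omega$ and that:*

*(i) $v\sim\nu$ is small with probability at least $1-C^{-11}$.*

*(ii) For every $X\subseteq M$ with $|X|\le ts$, with probability at least $1-C^{-11}$ there is $T\subseteq M\setminus X$ with $|T|\le s$ and $v(T)\ge\tau$.*

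*Then there exist:*

- *a set $A$ of at least $n/2$ bidders, and fixed small valuations for the others;*
- *for each $i\in A$, a function $z_i(v_i)$ taking at most $2^C+1$ values;*
- *for each tuple $z=(z_i)_{i\in A}$, pairwise disjoint regions $R_i(z)\subseteq M$, $i\in A$;*

*with the following property. Give each $i\in A$ the valuation $v_i=\bar v_i+\xi_i$, where the $\bar v_i$ are arbitrarily correlated copies of $\bar v$ and the noises are drawn independently. With probability at least $1-m^{-5}$, bidders outside $A$ receive nothing, and every item in the bundle $S_i$ of each $i\in A$ is essential and lies in $R_i(z)$.*

Bidders outside $A$ then contribute at most $nm^2\cdot m^{-5}\le1$ to the expected welfare. Hence

$$\mathbb E[\mathrm{OPT}]\le\alpha\Big(2+\sum_{i\in A}\mathbb E\,\bar v_i(S_i)\Big).\tag{1}$$

### 3.1 Constraints at one node

For a node $q$, let $V_i(q)$ be the set of valuations whose prescribed strategy for $i$ agrees with the path to $q$. A profile reaches $q$ exactly when it lies in $\prod_iV_i(q)$.

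Throughout this subsection, $q$ is an internal node and every $V_i(q)$ contains a small valuation. For two valuations of one bidder, $v\sim v'$ means that both reach $q$ and send the same message there. We use the same notation for profiles.

**Lemma 3.** *Suppose $v,v'\in V_i(q)$, $v\not\sim v'$ and $w\sim w'$. If $v'$ receives $(S,p)$ against $w'$, then $U_i(v,w)\ge v(S)-p$.*

*Proof.* Let the others play according to $w$, but switch to $w'$ after $q$ if $i$ sends the message of $v'$ there. Following the strategy of $v$ gives her $U_i(v,w)$. Following that of $v'$ gives her $(S,p)$. Now apply dominance. ∎

Put $K_r=2m^{2+4r}$ for $0\le r\le3$, and let $h_y^r(S)=K_r\mathbf 1[y\in S]$. A **$y$-threat** is a valuation $v+h_y^3$ with $v$ small, possibly zero. Since $\alpha nK_{r-1}<K_r/2$, the approximation guarantee gives two facts.

**(F1)** Let $r\in\{1,2\}$. If all values in $w$ are at most $K_{r-1}$, then for every item $y$ the menu against $w$ contains a bundle with $y$ at price at most $K_r/2$. Indeed, the valuation $h_y^r/2$ must win $y$, and it pays at most its value.

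**(F2)** A bidder with a $y$-threat wins $y$ if all other bidders' values are at most $K_2$.

The **probes** are the valuations $v+h_y^r$ with $v$ small and $1\le r\le3$, together with the nonzero unit-demand valuations with item values in $\{0,K_1,K_2,K_3,2K_3\}$. All probes lie in the domain. Each has the form $v+u$, where $v$ is small, $u$ is unit-demand and $u(M)\ge K_1$. Bidder $i$ is **intact** at $q$ if $V_i(q)$ contains all probes.

**Lemma 4.** *Let $i$ be intact, $r\in\{1,2\}$ and $D\subseteq M$. Let $w$ be a profile of the others that reaches $q$ and has all values at most $K_{r-1}$. Suppose some $j\ne i$ has, for every $y\in D$, a $y$-threat that is $\sim w_j$. Then the following hold for bidder $i$.*

*(a) If $v\in V_i(q)$ wins a bundle containing $y\in D$ at price below $K_r$ against some $w'\sim w$, then $v\sim h_y^r$.*

*(b) All probes $v+u$ with $u(M)\ge K_r$ and $u(M\setminus D)=0$ send the same message.*

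*Proof.* Let $w^y\sim w$ be obtained by giving $j$ her $y$-threat.

(a) Otherwise Lemma 3 gives $U_i(h_y^r,w^y)>0$. But $j$ wins $y$ in that profile, by (F2).

(b) We first show that $h_y^r\sim h_{y'}^r$ for $y,y'\in D$. If not, the probe $e=\max(h_y^r,h_{y'}^r)$ sends a different message from one of them, say $h_{y'}^r$. By (F1), $h_{y'}^r$ wins $y'$ against $w$ at price at most $K_r/2$. Lemma 3 then gives $U_i(e,w^y)>0$. In that profile $j$ wins $y$, so $e$ wins $y'$ at price below $K_r$. By (a), $e\sim h_{y'}^r$, a contradiction.

Now let $v+u$ be a probe as in (b), and let it receive $(S,p)$ against $w$. By (F1),
$$v(S)+u(S)-p\ge u(M)-K_r/2.$$
Since $v(S)\le m^2<K_r/2$, this implies $p<K_r$ and $u(S)>0$. So $S$ meets $D$, and (a) applies. ∎

An intact bidder is a **holder** if all her valuations $h_y^3$, $y\in M$, send one message, and some small valuation reaching $q$ also sends it. Whenever all the $h_y^3$ of a bidder send one message, we call it her **default** message.

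**Lemma 5.** *Let $j$ be a holder and let $i\ne j$ be intact. Then all probes of $i$ send one message. Moreover, $i$ receives nothing in any small profile reaching $q$ in which $j$ sends her default message and $i$ does not send hers.*

*Proof.* Apply Lemma 4 with $r=1$ and $D=M$. Part (b) gives the first claim. Part (a) gives the second, because a small valuation pays at most $m^2<K_1$. ∎

**Lemma 6.** *Suppose that $i$ and three other bidders are intact. If bidder $i$ has $v\sim v+h_y^2\sim v+h_y^3$ for some small $v$ and some item $y$, then $i$ is a holder.*

*Proof.* Apply Lemma 4(b) to each of the three other bidders, with $r=1$, $D=\{y\}$, and $i$ supplying the threat. Each of them has $h_y^1\sim h_y^3$.

Fix $y'\ne y$. We claim that one of the three also has $h_y^1\sim h_{y'}^3$. Consider the sequence of probes
$$h_y^3,\qquad\max(2h_y^3,h_{y'}^3),\qquad\max(h_y^3,2h_{y'}^3),\qquad h_{y'}^3.$$
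Take a profile reaching $q$ in which these three bidders have $h_y^1$ and all others are small. If one of the three switches to a probe in the sequence, then by (F1) she wins that probe's favorite item at price at most $K_2/2$. Also, each probe values its successor's favorite item at $K_3$ or more.

If the claim fails, each of the three has a probe in the sequence that is $\sim h_y^1$ while its successor is not. Give all three these probes at once. The messages at $q$ are unchanged, so Lemma 3 gives each of them positive utility. This is impossible, since they value only two items.

Let $j$ be the bidder provided by the claim. Apply Lemma 4(b) to $i$, with $r=2$, $D=\{y,y'\}$, $w_j=h_y^1$ and all other valuations small. It gives $v+h_y^2\sim h_y^3\sim h_{y'}^3$. Since $y'$ was arbitrary and $v\sim v+h_y^2$, bidder $i$ is a holder. ∎

### 3.2 Proof of Proposition 2

**Finding the round.** We walk down from the root. Initially all bidders are *alive*. A bidder who is *retired* is given a fixed small valuation and follows it from then on. At the current node $q$ we maintain two conditions:

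- Fewer than $t$ bidders are retired.
- Every alive bidder $i$ is intact, and $\nu(V_i(q))\ge1-\mathrm{depth}(q)\,C^{-10}\ge1-C^{-9}$.

Thus at least four bidders are alive, and every $V_i(q)$ contains a small valuation. The node $q$ is not a leaf, because by (F2) either of two intact bidders can win a given item in a profile reaching $q$.

Suppose some alive bidder $j$ is a holder. By Lemma 5, every alive bidder has a default message. Call an alive bidder $i$ *restless* if the valuations in $V_i(q)$ that send a non-default message have $\nu$-measure greater than $C^{-10}$. An alive bidder who is not restless is a holder. If there is such a bidder, choose $j$ to be one.

Retire the restless bidders other than $j$, one at a time. Give each a small valuation in $V_i(q)$ that sends a non-default message. Since $C^{-10}>2C^{-11}$, conditions (i) and (ii) let us do this so that the first $t$ bidders retired during the walk have pairwise disjoint sets, each of size at most $s$ and value at least $\tau$.

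The remaining alive bidders send their default messages. Let $q'$ be the resulting child. By Lemma 5, applied where each was retired, the retired bidders receive nothing in any small profile reaching $q'$.

There is a single small valuation that reaches $q'$ for all remaining alive bidders. If none of them is restless, this follows from a union bound. Otherwise only $j$ remains, and she is a holder. Give this valuation to all of them. The mechanism's welfare is then at most $\omega$. If $t$ or more bidders were retired, the optimum would be at least $t\tau>\alpha\omega$, a contradiction.

So fewer than $t$ bidders are retired. At least four remain, none of them is restless, and all are holders at $q$. Lemma 5 shows that all are intact at $q'$. Both conditions are maintained.

The walk therefore stops at an internal node $q$ with no alive holder. Let $A$ be the set of alive bidders.

**Utilities are determined at $q$.** Let $i\in A$, and let $w\sim w'$ be small profiles of the others. We claim that

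$$U_i(v,w)=U_i(v,w')\quad\text{for every small }v.\tag{2}$$

If $v\notin V_i(q)$, apply Lemma 5 at the node where $v$ leaves the path. Another alive bidder was a holder there and sent her default message. So both utilities are zero.

Now let $v\in V_i(q)$ receive $(S,p)$ against $w'$. By symmetry it suffices to show $U_i(v,w)\ge v(S)-p$. This is clear if $S=\emptyset$. Otherwise pick $y\in S$. By Lemma 6, there is $r\in\{2,3\}$ with $v'=v+h_y^r\not\sim v$. Let $v'$ receive $(S',p')$ against $w'$. Then
$$v(S')+K_r-p'\ \ge\ v'(S')-p'\ \ge\ v(S)+K_r-p.$$
Lemma 3 gives $U_i(v,w)\ge v(S')-p'\ge v(S)-p$, proving (2).

**Regions.** If $v_i$ is small and lies in $V_i(q)$, let $z_i(v_i)$ be its message at $q$. Otherwise put $z_i(v_i)=\bot$. If some coordinate of $z$ is $\bot$, all regions are empty. For any other attainable $z$, put $y\in R_i(z)$ if some small valuation of $i$ consistent with $z_i$ wins $y$ against *every* small profile consistent with $z_{-i}$. The regions are disjoint: two bidders could use their witnessing valuations in the same profile, and both would win $y$.

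In the random profile, some coordinate of $z$ is $\bot$ with probability at most $2m^{-7}$.

Next, fix everything except $\xi_i(y)$. The best utility among entries containing $y$ increases strictly with $\xi_i(y)$, while the best utility among the other entries is constant. These two utilities tie with probability at most $m^{-9}$. So, except with probability $nm\cdot m^{-9}\le m^{-6}$, every item won by a bidder in $A$ is essential.

Suppose neither failure occurs. The retired bidders then receive nothing. Let $y\in S_i$, let $w$ be the others' profile, and obtain $v_i^-$ from $v_i$ by lowering $\xi_i(y)$ by $m^{-10}$. The valuation $v_i^-$ is small. Since $y$ is essential, $U_i(v_i^-,w)<U_i(v_i,w)$. By (2), the same inequality holds against every small $w'\sim w$. Hence $v_i$ wins $y$ against every such $w'$, and $y\in R_i(z)$. ∎

## 4. Hiding an index

Put $N=C^{20}$ and $L=\lceil\log_2m\rceil\le\gamma$. Our three distributions have the following form, where we suppress the bidder index.

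Each bidder has a private set $P$, disjoint from a common random center $B$. Let $W=B\cup P$. Choose $J\in[N]$ uniformly and put $P_J=P$. The **decoys** $P_\ell$, $\ell\ne J$, are drawn independently from the conditional law of $P$ given $W$.

Let $\mathcal X$ consist of $W$, the list $(P_\ell)$, the noise, and possibly further parameters, freshly drawn from a law depending only on $W$. Then $J$ is independent of $\mathcal X$. Given $\mathcal X$, draw independent **secrets** $Y_1,\dots,Y_N$ with fresh randomness. The valuation is a function of $\mathcal X$ and the secrets.

**Lemma 7.** *Fix $i\in A$. Given $\mathcal X$, let $(Y'_\ell)$ be a fresh copy of her secrets, and compute $z$ from the original valuations. Then $(\mathcal X,J,z,Y_J)$ and $(\mathcal X,J,z,Y'_J)$ are within total variation distance $m^{-5}$.*

*Proof.* The secrets are independent given $\mathcal X$, so $\sum_\ell I(Y_\ell;z_i\mid\mathcal X)$ is at most the entropy of $z_i$, which is at most $C+1$. The index $J$ is uniform and independent of $\mathcal X$ and the secrets. Given $(\mathcal X,J)$, the other bidders' messages are independent of the secrets. Hence $I(Y_J;z\mid\mathcal X,J)\le(C+1)/N$. Apply Pinsker's inequality. ∎

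A *$p$-random subset* contains each element independently with probability $p$. In Sections 5 and 6, $B$ is a $\beta$-random subset of $M$, and each bidder independently draws $P$ as a $\pi$-random subset of $M\setminus B$. The decoys are then $\rho$-random subsets of $W$, where
$$\rho=\frac{(1-\beta)\pi}{\beta+(1-\beta)\pi}.$$

## 5. XOS valuations: proof of Theorem 1(a)

We may assume that $n\le\sqrt{m/\gamma}$ and that $n$ exceeds a large constant. Put $k=m/n\ge n\gamma$. We prove $\alpha=\Omega(n)$.

### 5.1 A maximal inequality

The next lemma says that shifting every coordinate by a constant compensates for choosing the best of $N$ random vectors. Let $G$ have independent nonnegative integer coordinates with $\Pr[G(x)\ge j]=2^{-j}$.

**Lemma 8.** *Let $u:\mathbb Z^W\to\mathbb R$ be such that raising any coordinate by $1$ raises $u$ by an amount in $[0,1]$. Let $b_1,\dots,b_N$ be random nonnegative integer vectors, each with independent coordinates satisfying $\Pr[b_\ell(x)\ge j]\le2^{1-j}$. Then*
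$$\mathbb E\max_\ell u(b_\ell-3\cdot\mathbf 1)\le\mathbb E\,u(G)+\log_{3/2}N.$$

*Proof.* By Jensen's inequality, it suffices to prove for each $b=b_\ell$ that

$$\mathbb E\,(3/2)^{u(b-3\cdot\mathbf 1)}\le(3/2)^{\mathbb E u(G)}.\tag{3}$$

First take one coordinate. Normalize $u(0)=0$, and put $\Delta_j=u(j)-u(j-1)\in[0,1]$. Telescoping and convexity give
$$(3/2)^{u(G)}-1=\sum_{j=1}^{G}\big((3/2)^{\Delta_j}-1\big)(3/2)^{u(G)-u(j)}\le\sum_{j=1}^G\frac{\Delta_j}{2}(3/2)^{G-j}.$$
Since $\mathbb E[\mathbf 1_{G\ge j}(3/2)^{G-j}]=2^{1-j}$, the right side has expectation $\sum_{j\ge1}\Delta_j2^{-j}=\mathbb Eu(G)$.

For $j\ge1$ we have $\Pr[b-3\ge j]\le\frac14\Pr[G\ge j]$. As $u$ is nondecreasing,
$$\mathbb E(3/2)^{u(b-3)}\le1+\tfrac14\mathbb E\big[(3/2)^{u(G)}-1\big]\le1+\tfrac14\mathbb Eu(G)\le(3/2)^{\mathbb Eu(G)}.$$

For several coordinates, apply this to one coordinate at a time. Averaging $u$ over a coordinate preserves the hypothesis on $u$, so (3) follows. ∎

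### 5.2 The distribution

Take $\beta=16/n$ and $\pi=1/n$, so that $1/33\le\rho\le1/16$. The further parameters are independent vectors $g_1,\dots,g_N$ indexed by $M$, with independent coordinates distributed as $\min\{G(x),L\}$. Each secret $Y_\ell$ is an $m^{-2}$-random subset of $M\setminus W$. Define
$$a_\ell(x)=\begin{cases}L+g_\ell(x)+4,&x\in P_\ell\cup Y_\ell,\\ L+g_\ell(x),&x\in W\setminus P_\ell,\\ 0,&\text{otherwise,}\end{cases}\qquad\bar v(S)=\max_\ell a_\ell(S).$$

Every clause has total weight at most $H=(2L+4)\max_\ell|Y_\ell|$ outside $W$. Thus

$$\bar v(S)\le(2L+4)|S\cap W|+H.\tag{4}$$

We have $\Pr[\max_\ell|Y_\ell|\ge j]\le Nm^{-j}$. Hence $H=O(\gamma)$ both in expectation and with probability at least $1-C^{-12}$.

By a Chernoff bound, $|W|\le34k$ except with probability $e^{-k}\le C^{-12}$. So (4) gives condition (i) of Proposition 2 with $\omega=O(Lk+n\gamma)=O(Lk)$.

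For (ii), take $t=\lfloor n/2\rfloor$, $s=\lfloor k\rfloor$ and $\tau=Ls$. If $|X|\le m/2$, then $|W\setminus X|$ has mean at least $8k$, and is at least $k$ except with probability $e^{-k}$. This proves (ii).

If $\alpha\ge t\tau/\omega=\Omega(n)$, we are done. Otherwise Proposition 2 applies. Fix $i\in A$, and write $S$ for her bundle and $U$ for her utility. Let $\mathcal E$ be the event that $\bar v(S)=a_J(S)$.

### 5.3 Private items are won mainly through clause $J$

We show that

$$\mathbb E|S\cap P|\le4\,\mathbb E\big[\mathbf 1_{\mathcal E}|S\cap P|\big]+3\,\mathbb E|S\cap B|+O(\gamma).\tag{5}$$

Condition on $B,P,J,\xi$ and the other bidders' valuations. This fixes her menu. For $b\in\mathbb Z^W$, define
$$u(b)=\max_{(T,p)\text{ in the menu}}\Big\{\sum_{x\in T\cap W}\big(L+b(x)\big)+4|T\cap P|+\xi(T)-p\Big\}.$$
This function satisfies the hypothesis of Lemma 8, and $u(g_J)\le U$.

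Put $b_J=g_J$, and $b_\ell=g_\ell+4\cdot\mathbf 1_{P_\ell}$ for $\ell\ne J$, all restricted to $W$. Each of these vectors has independent coordinates, and
$$\Pr[b_\ell(x)\ge j]\le2^{-j}+\rho\,2^{4-j}\le2^{1-j}.$$
Truncating $G$ at $L$ lowers $\mathbb Eu(G)$ by at most $m2^{-L}\le1$. Lemma 8 therefore gives

$$\mathbb E\max_\ell u(b_\ell-3\cdot\mathbf 1)\le\mathbb Eu(g_J)+O(\gamma)\le\mathbb EU+O(\gamma).\tag{6}$$

Now bound $u$ from below using the entry she actually receives. If $\mathcal E$ fails, some $\ell\ne J$ has $\bar v(S)=a_\ell(S)$, and
$$u(b_\ell-3\cdot\mathbf 1)\ge U-H+|S\cap P|-3|S\cap B|.$$
If $\mathcal E$ holds, then
$$u(b_J-3\cdot\mathbf 1)\ge U-H-3|S\cap P|-3|S\cap B|.$$
Substituting these bounds into (6) and averaging over the conditioning proves (5).

### 5.4 Winning through clause $J$ requires a large region

We show that

$$\mathbb E\big[\mathbf 1_{\mathcal E}|S\cap P|\big]\le\frac2n\,\mathbb E|R_i(z)|+1.\tag{7}$$

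For an item $x$, let $\mathcal E_x$ be the event that $x$ is essential and some optimal menu entry $(T,p)$ has $\bar v(T)=a_J(T)$.

This event is preserved if we lower the weights $a_\ell(x)$ for $\ell\ne J$. The entry $(T,p)$ keeps its utility, no entry gains utility, and entries without $x$ remain strictly suboptimal.

Fix $B$ and an item $x\notin B$. Condition also on the other bidders' valuations, on $J,\xi$ and all the $g_\ell$, and on the memberships of all items other than $x$. Compare the cases $x\in P$ and $x\in Y_J$. The weight $a_J(x)$ is the same in both. For $\ell\ne J$:

- If $x\in P$, then $a_\ell(x)\ge(L+g_\ell(x)+4)\,\mathbf 1[x\in P_\ell]$.
- If $x\in Y_J$, then $a_\ell(x)=(L+g_\ell(x)+4)\,\mathbf 1[x\in Y_\ell]$.

These indicators are independent over $\ell$, with means $\rho$ and $m^{-2}\le\rho$ respectively. We can therefore couple the two cases so that no decoy weight is larger in the second. It follows that
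$$\Pr[\mathcal E_x\mid x\in P]\le\Pr[\mathcal E_x\mid x\in Y_J].$$

The two cases have probabilities $1/n$ and $(1-1/n)m^{-2}$. Since $\mathcal E_x$ implies $x\in S$,
$$\Pr[x\in P\text{ and }\mathcal E_x]\le\frac{2m^2}{n}\Pr[x\in S\cap Y_J].$$
Except with probability $m^{-5}$, every item of $S$ is essential. Summing over $x$ and removing the conditioning gives
$$\mathbb E\big[\mathbf 1_{\mathcal E}|S\cap P|\big]\le\frac{2m^2}{n}\mathbb E|S\cap Y_J|+m^{-4}.$$
Finally, Proposition 2 and Lemma 7 give
$$\mathbb E|S\cap Y_J|\le\mathbb E|R_i(z)\cap Y'_J|+2m^{-4}\le m^{-2}\,\mathbb E|R_i(z)|+2m^{-4}.$$
This proves (7).

### 5.5 Conclusion

The regions are disjoint, and so are the allocated bundles. Hence $\sum_i|R_i(z)|\le m$ and $\sum_i\mathbb E|S_i\cap B|\le16k$. Summing (5) and (7) over $A$ and using (4), we obtain
$$\sum_{i\in A}\mathbb E\,\bar v_i(S_i)=O\big(L(k+n\gamma)\big)=O(Lm/n).$$

Each item lies in the set $W$ of some bidder in $A$ with probability at least $1-(1-1/n)^{n/2}\ge1/3$. Every clause of that bidder gives it weight at least $L$. Thus $\mathbb E[\mathrm{OPT}]\ge Lm/3$, and (1) gives $\alpha=\Omega(n)$. ∎

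## 6. Gross substitutes: proof of Theorem 1(b)

Put $c=20\gamma$, $d=4Lc$ and $\sigma=(m/d)^{1/4}$. It suffices to prove $\alpha=\Omega(\sigma/L^4)$, and we may assume that $\sigma$ is large. Use $n=\lfloor\sigma^3\rfloor$ bidders, and put $k=m/n=\Theta(\sigma d)$.

### 6.1 A matroid

**Lemma 9.** *Let $F_1,\dots,F_N\subseteq W$, and suppose any $L$ of them have at most $d/2$ common items. Write $F_{\mathcal J}=\bigcap_{\ell\in\mathcal J}F_\ell$, with $F_\emptyset=W$. The sets $I\subseteq W$ satisfying*
$$|I\cap F_{\mathcal J}|\le d-c|\mathcal J|\qquad\text{for all }\mathcal J\subseteq[N]\text{ with }|\mathcal J|\le L$$
*are the independent sets of a matroid.*

*Proof.* The family is nonempty and closed downward. By the hypothesis, the inequality also holds whenever $L\le|\mathcal J|\le2L$.

Fix an independent $I$. Call $\mathcal J$ tight if $|\mathcal J|\le L$ and equality holds. If $\mathcal J$ and $\mathcal J'$ are tight, then
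$$|I\cap F_{\mathcal J}|+|I\cap F_{\mathcal J'}|\le|I\cap F_{\mathcal J\cap\mathcal J'}|+|I\cap F_{\mathcal J\cup\mathcal J'}|$$
forces $\mathcal J\cap\mathcal J'$ to be tight.

Suppose $I'$ is independent, $|I'|>|I|$, and no element of $I'\setminus I$ can be added to $I$. Each such element lies in $F_{\mathcal J}$ for some tight $\mathcal J$. Hence they all lie in $F_{\mathcal J_0}$, where $\mathcal J_0$ is the intersection of all tight index sets. Then $|I'\cap F_{\mathcal J_0}|>|I\cap F_{\mathcal J_0}|=d-c|\mathcal J_0|$, a contradiction. ∎

This matroid has rank at most $d$, and each $F_\ell$ has rank at most $d-c$. A $d$-element subset of $W$ is independent if it has at most $3d/4$ elements in each $F_\ell$.

### 6.2 The distribution

Take $\beta=\pi=\sigma^{-2}$, so that $\rho\le1/2$. The further parameters are:

- $\lambda\in\{1,\dots,2L\}$, with $\Pr[\lambda\ge j]=2^{1-j}$ in this range;
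- an independent $\theta$, uniform on $\{2^{-1},\dots,2^{-L}\}$;
- a $\frac{1-\theta}{n(1-\pi)}$-random subset $Q$ of $M\setminus W$.

The secret $Y_\ell$ is a $\frac{\theta}{n\pi}$-random subset of $P_\ell$. Put $F_\ell=P_\ell\setminus Y_\ell$. Let $\mathrm{rk}(S)$ be the rank of $S\cap W$ in the matroid of Lemma 9, or zero if the hypothesis of that lemma fails. With $\kappa=140L^2$, define the GS valuation
$$\bar v(S)=\lambda|S\cap Q|+\kappa\,\mathrm{rk}(S).$$

The hypothesis rarely fails, even given everything except the decoys and their secrets. The intersection of any $L-1$ decoys has binomial size with mean at most $2$. Its size reaches $d/2$ with probability at most $2^{d/2}/(d/2)!\le2^{-d/2}$. The failure probability is therefore at most $N^L2^{-d/2}=C^{-20L}$.

Identical copies of the noisy valuation have optimal welfare at most $2L|Q|+\kappa|W|+1$. Chernoff bounds give condition (i) with $\omega=O(L^2m/\sigma^2)$.

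Given $\theta$, items lie in $Q$ independently, each with probability at least $1/(4n)$. Chernoff bounds thus give (ii) with $t=\lfloor n/2\rfloor$ and $s=\tau=\lfloor k/16\rfloor$. Since $t\tau/\omega=\Omega(\sigma^2/L^2)$, either we are done or Proposition 2 applies.

### 6.3 Welfare

Fix $i\in A$, with bundle $S$, payment $p$ and utility $U$. Condition on $B$ and the other bidders' valuations, and put $Z=Q\cup Y_J$. An item outside $B$ lies in $Q$ with probability $(1-\theta)/n$ and in $Y_J$ with probability $\theta/n$, but never in both. Hence $Z$ is independent of $(\lambda,\theta)$. Given $Z,\lambda,\theta$, the set $Y_J$ is a $\theta$-random subset of $Z$.

Define
$$f(\lambda)=\max_{(S',p')\text{ in the menu}}\{\lambda|S'\cap Z|-p'\}.$$
Choose a maximizing entry $(S^0,p^0)$ by a fixed rule, and put $T=S^0\cap Z$. We first bound $\mathbb E|T|$.

Condition further on $Z$ and $\lambda$, and suppose $4d\le|T|\le2k$. With probability $1/L$ we have $2d\le\theta|T|<4d$. Given this, with probability at least $1/2$ all of the following hold:

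1. $d\le|T\cap Y_J|\le8d$, by Chernoff bounds.
2. The hypothesis of Lemma 9 holds.
3. Each decoy contains at most $3d/4$ of the first $d$ elements of $T\cap Y_J$. By Hoeffding's inequality, this fails with probability at most $Ne^{-d/8}$.

Those $d$ elements also avoid $F_J$, so $\mathrm{rk}(S^0)=d$. Comparing her actual entry with $(S^0,p^0)$ gives
$$f(\lambda)-8d\lambda+\kappa d\ \le\ U\ \le\ f(\lambda)+\kappa\,\mathrm{rk}(S)+1.$$
By the choice of $\kappa$, this gives $\mathrm{rk}(S)\ge d-c/2$. Since $\mathrm{rk}(F_J)\le d-c$ and $W\setminus F_J=Y_J\cup B$, we get
$$|S\cap Y_J|+|S\cap B|\ge c/2.$$
Also $|T|\le16Lc/\theta$ and $1/\theta\le k/d$. So with conditional probability at least $1/(2L)$,
$$|T|\le32L\Big(\frac{|S\cap Y_J|}{\theta}+\frac kd|S\cap B|\Big).$$
A Chernoff bound gives $m\Pr[|Z|>2k]\le1$. Removing all conditioning, we obtain

$$\mathbb E|T|\le4d+1+64L^2\,\mathbb E\Big[\frac{|S\cap Y_J|}{\theta}+\frac kd|S\cap B|\Big].\tag{8}$$

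Since $1/\theta\le2m$, Proposition 2 and Lemma 7 give
$$\mathbb E\frac{|S\cap Y_J|}{\theta}\le\mathbb E\frac{|R_i(z)\cap Y'_J|}{\theta}+1\le\frac{\mathbb E|R_i(z)|}{n\pi}+1.$$
Sum (8) over $A$, using the disjointness of the regions and of the bundles:

$$\sum_{i\in A}\mathbb E|T_i|=O\Big(nd+L^2\Big(n+\frac{m}{n\pi}+\frac{k\beta m}{d}\Big)\Big)=O(L^2m/\sigma).\tag{9}$$

It remains to relate $T$ to her actual value. Individual rationality gives
$$f(\lambda+1)\ge(\lambda+1)|S\cap Q|-p\ge|S\cap Q|-\kappa d-1.$$
The variable $\lambda$ is independent of the function $f$, and $0\le f(j)\le jm$. Also $\Pr[\lambda=j]\le2\Pr[\lambda=j+1]$ for $j<2L$, while $\Pr[\lambda=2L]\le2m^{-2}$. As prices are nonnegative,
$$\mathbb Ef(\lambda+1)\le2\,\mathbb Ef(\lambda)+1\le4L\,\mathbb E|T|+1.$$
Therefore
$$\mathbb E\,\bar v(S)\le2L\,\mathbb E|S\cap Q|+\kappa d=O(L^2\,\mathbb E|T|+L^3d).$$
By (9), the sum over $A$ is $O(L^4m/\sigma)$.

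The sets $Q$ of the bidders in $A$ cover $\Omega(m)$ items in expectation, so $\mathbb E[\mathrm{OPT}]=\Omega(m)$. Now (1) gives $\alpha=\Omega(\sigma/L^4)$. ∎

## 7. General valuations: proof of Theorem 1(c)

Use $n=m^2$ bidders. Put $k=200\gamma$ and $r=\lfloor m/k\rfloor-1$. Choose uniformly random disjoint $k$-element sets $B,D_1,\dots,D_r$. Each bidder independently chooses $P$ uniformly from $D_1,\dots,D_r$. Her decoys are then uniform $k$-element subsets of $W=B\cup P$.

Each secret $Y_\ell$ is a bit that equals $1$ with probability $1/m$. Let $\bar v(S)=1$ if $S$ contains some $P_\ell$ with $Y_\ell=1$, and $\bar v(S)=0$ otherwise.

A uniform half of a $2k$-element set is a $\frac12$-random subset conditioned on an event of probability at least $1/(2k+1)$. So independent uniform halves of two such sets that share at least $k$ items are disjoint with probability at most $(2k+1)^2(3/4)^k\le C^{-80}$. By a union bound, except with probability $C^{-12}$, all decoys of all bidders intersect pairwise, and so do the $N$ sets of each single bidder. This gives (i) with $\omega=2$.

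For (ii), take $\delta=10^{-7}$, $s=k$, $t=\lfloor\delta m/k\rfloor$ and $\tau=1$. If $|X|\le\delta m$, then
$$\Pr[|W\cap X|\ge\gamma]\le\binom{2k}{\gamma}\delta^\gamma\le C^{-12}.$$
Given any other $W$, each $\ell$ independently satisfies $P_\ell\cap X=\emptyset$ and $Y_\ell=1$ with probability at least $4^{-\gamma}/m\ge C^{-3}$. Since $N=C^{20}$, condition (ii) follows. So either $\alpha\ge t/2=\Omega(m/\gamma)$, or Proposition 2 applies.

In the latter case, except with probability $C^{-12}$, at most one bidder receives a bundle containing a decoy. By Proposition 2 and Lemma 7, each $i\in A$ satisfies
$$\Pr[P\subseteq S_i\text{ and }Y_J=1]\le\frac1m\Pr[P\subseteq R_i(z)]+2m^{-5}.$$
At most $m$ regions are nonempty, so $\sum_{i\in A}\mathbb E\,\bar v_i(S_i)=O(1)$.

On the other hand, for each $j$, some bidder in $A$ has $P=D_j$ and $Y_J=1$ with probability at least $1-(1-\frac1{rm})^{m^2/2}\ge1/3$. Thus $\mathbb E[\mathrm{OPT}]\ge r/3$, and (1) gives $\alpha=\Omega(m/\gamma)$. ∎
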